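\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vmo}{VMO}
\DeclareMathOperator{\bmo}{BMO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{theorema}{Theorem A}
\numberwithin{equation}{section}

\begin{document}

\title[The two-phase problem without flatness]{The two-phase problem for harmonic measure in VMO without flatness}
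\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega^+$ and $\omega^-$ be the interior and exterior harmonic measures of a bounded two-sided NTA domain in $\R^{n+1}$, $n\geq2$. With no flatness assumption, we prove that $\log\frac{d\omega^-}{d\omega^+}\in\vmo(\omega^+)$ if and only if the domain is chord-arc and, at small scales, its boundary and its unit normal approach those of nodal domains of harmonic polynomials of bounded degree. This extends the theorems of Prats and Tolsa and of Tolsa and Toro to boundaries with singular points. The direct implication follows from a local theorem for two arbitrary disjoint domains: if $\frac{d\omega^-}{d\omega^+}$ has small oscillation and a single ball is doubling for $\omega^+$, then the support of $\omega^\pm$ is locally AD regular and has big pieces of Lipschitz graphs. That theorem also gives an estimate for the normal which is linear in the oscillation.
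\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the two-phase problem for harmonic measure. One is given two disjoint domains $\Omega^+,\Omega^-\subset\R^{n+1}$ with harmonic measures $\omega^+,\omega^-$, and one asks what the regularity of the density
$$h=\frac{d\omega^-}{d\omega^+}$$
says about the common boundary. By the works of Azzam, Mourgoglou, Tolsa and Volberg \cite{AMT1}, \cite{AMTV}, both measures are $n$-rectifiable on any set where they are mutually absolutely continuous. For complementary non-tangentially accessible (NTA) domains, the condition $\omega^-\in A_\infty(\omega^+)$ is characterized in \cite{AMT2} by the existence of joint big pieces of chord-arc subdomains. These results describe only a part of the boundary that carries harmonic measure. Indeed, \cite{AMT2} contains a planar example in which the $A_\infty$ condition holds and the boundary has non-$\sigma$-finite length.

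Much more can be said if $\log h\in\vmo(\omega^+)$ and the boundary is known beforehand to be flat. Below, $N$ is the inner unit normal of $\Omega^+$, $\sigma$ is the surface measure, and the suprema run over balls centered in the boundary.

\begin{theorema}[Prats and Tolsa \cite{PT}; Tolsa and Toro \cite{TT}]
Suppose that $\Omega^+$ is bounded, that $\Omega^+$ and $\Omega^-=\R^{n+1}\setminus\overline{\Omega^+}$ are NTA, and that $\Omega^+$ is $\delta$-Reifenberg flat for a sufficiently small $\delta$. The following are equivalent:
\begin{itemize}
\item[(i)] $\omega^+\ll\omega^-\ll\omega^+$ and $\log h\in\vmo(\omega^+)$.
\item[(ii)] $\Omega^+$ is vanishing Reifenberg flat, $\Omega^\pm$ have joint big pieces of chord-arc subdomains, and $\lim_{\rho\to0}\sup_{r(B)\le\rho}\fint_B|N-N_B|\,d\omega^+=0$, where $N_B$ is the inner normal of a best approximating plane in $B$.
\item[(iii)] $\Omega^+$ is a chord-arc domain and $N\in\vmo(\sigma)$.
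\end{itemize}
\end{theorema}

The equivalence of (i) and (ii) is from \cite{PT}, and (iii) was added in \cite{TT}. Tolsa \cite{To2} later showed that $N_B$ cannot be replaced in (ii) by the $\omega^+$-mean of $N$.

Theorem A is false without flatness. The obstruction comes from harmonic polynomials $P$ for which both sets $\{\pm P>0\}$ are NTA, such as $x_1^2+x_2^2-x_3^2-x_4^2$. Kenig and Toro \cite{KT06} proved that, in general, (i) forces $\partial\Omega^+$ to be close in Hausdorff distance, at small scales, to zero sets of harmonic polynomials of bounded degree. Badger \cite{Ba} and Badger, Engelstein and Toro \cite{BET1} studied the blowups and showed that the singular set is closed and has dimension at most $n-2$. For H\"older data see \cite{En}, \cite{BET2}, \cite{Mc}, and for blowups in general domains see \cite{AM}. It is observed in \cite{BET3} that the theorem of Tolsa and Toro can be localized to the set of flat points. However, as far as we know, no geometric characterization of (i) was available in the presence of singular points, and it had not been proved that (i) implies $\HH^n(\partial\Omega^+)<\infty$.

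Our first theorem settles both questions. Let $\PP_d$ be the set of non-constant harmonic polynomials of degree at most $d$. For $P\in\PP_d$ put $Z_P=\{P=0\}$, $N_P=\nabla P/|\nabla P|$, and
$$D(B,P)=\frac1{r(B)}\max\Big\{\sup_{y\in\partial\Omega^+\cap B}\dist(y,Z_P),\ \sup_{y\in Z_P\cap B}\dist(y,\partial\Omega^+)\Big\}.$$

\begin{theorem}\label{teo1}
Let $n\ge2$. Suppose that $\Omega^+\subset\R^{n+1}$ is bounded and that $\Omega^+$ and $\Omega^-=\R^{n+1}\setminus\overline{\Omega^+}$ are NTA domains. Let $\omega^\pm$ be their harmonic measures with poles $p^\pm\in\Omega^\pm$, and let $\sigma=\HH^n|_{\partial\Omega^+}$. The following are equivalent:
\begin{itemize}
\item[(a)] $\omega^+\ll\omega^-\ll\omega^+$ and $\log h\in\vmo(\omega^+)$.
\item[(b)] $\Omega^+$ is a chord-arc domain and, for some $d\geq1$,
$$\lim_{\rho\to0}\,\sup_{r(B)\le\rho}\,\inf_{P\in\PP_d}\Big(D(B,P)+\fint_B|N-N_P|\,d\sigma\Big)=0.$$
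\item[(c)] For some $d\geq1$,
$$\lim_{\rho\to0}\,\sup_{r(B)\le\rho}\,\inf_{P\in\PP_d}\Big(D(B,P)+\frac{|\HH^n(\partial\Omega^+\cap B)-\HH^n(Z_P\cap B)|}{r(B)^n}\Big)=0.$$
\end{itemize}
When these conditions hold, the Poisson kernels $d\omega^\pm/d\sigma$ belong to the reverse H\"older class $B_p(\sigma)$ for every $p\in(1,\infty)$.
\end{theorem}

Conditions (b) and (c) do not involve harmonic measure. The term $D(B,P)$ cannot be omitted from (b). Near a vertex of a cube one has $N=N_P$ with $P=x_1\cdots x_{n+1}$, yet the cube does not satisfy (a), because the boundary of a wedge is not the zero set of a polynomial. Nor is $D(B,P)$ alone enough in (c), since there are vanishing Reifenberg flat domains with infinite surface measure.

The regularity of the boundary does not depend on the NTA condition either. Let $\Omega^\pm$ be any two disjoint domains, and set
$$\Sigma=\supp\omega^+\cup\supp\omega^-,\qquad\sigma=\HH^n|_\Sigma.$$
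The set $\Sigma$ differs from $\partial\Omega^+\cup\partial\Omega^-$ by a polar set, which is empty for Wiener regular domains. For a ball $B$ centered in $\Sigma$, consider the total variation
$$\osc(B)=\bigg\|\frac{\omega^+|_B}{\omega^+(B)}-\frac{\omega^-|_B}{\omega^-(B)}\bigg\|,$$
with $\osc(B)=2$ if one of the denominators vanishes. Write $m_{\mu,B}f=\fint_Bf\,d\mu$. If $\omega^+\ll\omega^-\ll\omega^+$, then $\osc(B)=\fint_B|h/m_{\omega^+,B}h-1|\,d\omega^+$.

\begin{theorem}\label{teo2}
Let $n\geq2$, $K\geq1$ and $1<p<\infty$. There are an integer $d=d(n,K)$ and constants $\eta_0,C>0$, depending on $n,K,p$, with the following property. Let $\Omega^\pm\subset\R^{n+1}$ be disjoint domains, let $B_0$ be a ball centered in $\Sigma$ with $p^\pm\notin100B_0$, and let $0<\eta\le\eta_0$. Assume that
$$\omega^+(100B_0)\le K\,\omega^+(B_0)\quad\text{and}\quad\osc(B)\le\eta\ \text{ for all balls $B\subset100B_0$ centered in $\Sigma$.}$$
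Then $\Omega^+$ has locally finite perimeter in $B_0$, with perimeter measure $\sigma$, and $\omega^+,\omega^-,\sigma$ are mutually absolutely continuous in $B_0$. Put $k^\pm=d\omega^\pm/d\sigma$. Every ball $B$ centered in $\Sigma$ with $8B\subset B_0$ satisfies:
\begin{itemize}
\item[(a)] $\sigma(B)\le Cr(B)^n$, $|\Omega^\pm\cap B|\geq C^{-1}|B|$, and $\sigma(B\cap\Gamma)\geq C^{-1}r(B)^n$ for some Lipschitz graph $\Gamma$ with slope at most $2$.
\item[(b)] $\omega^\pm(2B)\le C\omega^\pm(B)$ and $\big(\fint_B(k^\pm)^p\,d\sigma\big)^{1/p}\le C\,m_{\sigma,B}k^\pm$.
\item[(c)] There is a harmonic polynomial $P$ of degree at most $d$ such that, for both signs,
$$\bigg(\fint_B\Big|\frac{k^\pm}{m_{\sigma,B}k^\pm}\,N-\nabla P\Big|^p\,d\sigma\bigg)^{1/p}\le C\eta+C\Big(\frac{r(B)}{r(B_0)}\Big)^{1/2}.$$
\end{itemize}
\end{theorem}

No capacity density condition, corkscrew condition or finiteness of $\sigma$ is assumed, and doubling is required for one ball only. By contrast, the two-phase results for Poisson kernels in \cite{BH} and \cite{BEGTZ} take AD regularity as a hypothesis. The linear dependence on $\eta$ in (c) is of the right order, since $\osc(B)$ is at most the sum of the two left hand sides.

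We record two consequences. The first has no doubling hypothesis, and it applies, for instance, when $\log h$ is uniformly continuous.

\begin{coro}\label{coro1}
Let $\Omega^\pm\subset\R^{n+1}$, $n\geq2$, be disjoint domains with $\lim_{\rho\to0}\sup_{r(B)\le\rho}\osc(B)=0$. Let $S$ be the set of $x\in\Sigma$ such that $\omega^+(B(x,r))=O(r^m)$ as $r\to0$, for every $m$. Then $S$ is closed and $\omega^\pm(S)=0$. For each $p\in(1,\infty)$, every $x\in\Sigma\setminus S$ is the center of a ball $B_0$ for which the conclusions of Theorem \ref{teo2} hold, with $K$ depending on $x$.
\end{coro}

The set $S$ is empty if $\omega^+$ is doubling. We do not know if it is always empty. For the second consequence, put $\|f\|_{*,\mu}=\lim_{\rho\to0}\sup_{r(B)\le\rho}\fint_B|f-m_{\mu,B}f|\,d\mu$.

\begin{coro}\label{coro2}
Let $\Omega^\pm$ be as in Theorem \ref{teo1}, with $\omega^+\ll\omega^-\ll\omega^+$. There are $\eta_1,C>0$, depending on $n$ and the doubling constant of $\omega^+$, such that $\Omega^+$ is a chord-arc domain whenever $\|\log h\|_{*,\omega^+}\le\eta_1$. If in addition $\Omega^+$ is $\delta$-Reifenberg flat, with $\delta$ small enough, then
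$$\|N\|_{*,\sigma}\le C\,\|\log h\|_{*,\omega^+}.$$
\end{coro}

This contains (i) $\Rightarrow$ (iii) of Theorem A. It also replaces the qualitative small-$\bmo$ statement at the end of \cite[Section 3]{PT} by a linear bound.

The proof of Theorem \ref{teo2} starts from the difference $v$ of the two normalized Green functions, a function already used in \cite{KT06} and \cite{En}. Its Laplacian is a measure $\nu$ of mass at most $\eta$, so $\nabla v$ differs from the gradient of a harmonic function $H$ by the Riesz transform of $\nu$. The idea of applying a weak $(1,1)$ bound to this transform comes from \cite{PT}; see also \cite{BH}. In \cite{PT} the bound is taken with respect to $\omega^+$, and the rectifiability criterion of \cite{GT} is needed to keep the density of $\omega^+$ from degenerating.

The new point here is to stop on the size of the truncated Riesz transforms of $\nu$. Away from the critical set of $H$, the centers of the stopping balls then lie on Lipschitz graphs, and the weak $(1,1)$ bound on those same graphs shows that the stopping balls have small $n$-dimensional content. This controls all of $\Sigma$, including the part that harmonic measure might not see. We treat the critical set as Hardt and Simon \cite{HS} do for nodal sets, and we iterate the covering as in \cite{HS} and \cite{TT}. Doubling is propagated by a three-annulus argument in the spirit of \cite{Si}. Neither \cite{GT}, nor the Alt--Caffarelli--Friedman formula, nor Theorem A is used. For the converse part of Theorem \ref{teo1} we compare the Green function with a polynomial by means of the solution of the regularity problem by Mourgoglou and Tolsa \cite{MT}.

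Section \ref{secprelim} collects the known results that we need. Theorem \ref{teo2} and its corollaries are proved in Section \ref{sec3}, and Theorem \ref{teo1} in Sections \ref{sec4} and \ref{sec5}.

\section{Preliminaries}\label{secprelim}

Throughout, $n\geq2$. Balls are open, $r(B)$ is the radius of $B$, $tB$ is its concentric dilate, and $\BB=B(0,1)$. Lebesgue measure is denoted by $|\cdot|$, and $a_+=\max(a,0)$. The notation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. For non-zero vectors we will use
\begin{equation}\label{equnit}
\Big|\frac a{|a|}-\frac b{|b|}\Big|\le\frac{2|a-b|}{|b|}.
\end{equation}

\subsection{Rectifiability and Riesz transforms}

By a Lipschitz graph we mean a rotated graph of a $2$-Lipschitz function on $\R^n$. A closed set $E$ is AD regular if $\HH^n(E\cap B)\approx r(B)^n$ for all balls centered in $E$ with $r(B)\le\diam E$. It has big pieces of Lipschitz graphs if for each such ball there is a Lipschitz graph $\Gamma$ with $\HH^n(E\cap B\cap\Gamma)\gtrsim r(B)^n$. For sets of finite perimeter we refer to \cite[Chapter 5]{EG}.

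For a finite signed measure $\nu$ in $\R^{n+1}$, let
$$\RR_t\nu(x)=\int_{|x-z|>t}\frac{x-z}{|x-z|^{n+1}}\,d\nu(z),\qquad\RR_*\nu=\sup_{t>0}|\RR_t\nu|,\qquad\MM_n\nu(x)=\sup_{t>0}\frac{|\nu|(B(x,t))}{t^n}.$$
The next statement combines David's $L^2$ bound (see \cite{DS}) with Calder\'on--Zygmund theory (see \cite[Chapter 2]{To1}). The measure $\nu$ need not be supported in $E$.

\begin{theorem}\label{teocz}
Let $E$ be AD regular with big pieces of Lipschitz graphs, and let $\mu=\HH^n|_E$. Then
$$\mu(\{\MM_n\nu+\RR_*\nu>t\})\lesssim\frac{\|\nu\|}t,\qquad\|\MM_n(f\mu)+\RR_*(f\mu)\|_{L^p(\mu)}\lesssim\|f\|_{L^p(\mu)}\quad(1<p<\infty).$$
The constants depend only on $n$, $p$ and the constants in the hypotheses.
\end{theorem}

\subsection{Green functions}

Let $\mathcal E(x)=c_n|x|^{1-n}$ satisfy $-\Delta\mathcal E=\delta_0$, and write $U\nu=\mathcal E*\nu$. Let $\Omega$ be a domain and $\omega$ its harmonic measure with pole $p$. The function $g=\mathcal E(\cdot-p)-U\omega$ is non-negative, equals the Green function in $\Omega$, and vanishes outside $\Omega$ except on a polar set (see \cite{AG}). Away from $p$ it is subharmonic, with $\Delta g=\omega$. If $p\notin B$, we denote by $\wh g_B$ the harmonic function $g+U(\omega|_B)$ in $B$.

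\begin{lemma}\label{lemgreen}
Let $B=B(x,r)$ with $p\notin B$. With constants depending only on $n$,
\begin{gather}
\sup_{\frac34B}g\le\sup_{\frac34B}\wh g_B\lesssim\wh g_B(x),\qquad|\tfrac34B\setminus\Omega|\;\wh g_B(x)\lesssim r^2\omega(B),\label{eqg1}\\
\omega(\tfrac12B)\lesssim r^{-2}\int_{\frac34B}g.\label{eqg2}
\end{gather}
\end{lemma}

\begin{proof}
We have $\wh g_B\geq g\geq0$, so $\wh g_B\approx\wh g_B(x)$ in $\frac34B$ by Harnack's inequality. Moreover, $\wh g_B=U(\omega|_B)$ a.e.\ in $B\setminus\Omega$, and $\int_BU(\omega|_B)\lesssim r^2\omega(B)$. This gives \eqref{eqg1}. For \eqref{eqg2}, test $\Delta g=\omega$ against a cutoff function.
\end{proof}

\begin{lemma}\label{lempoint}
Suppose that, in an open set $W\not\ni p$, the domain $\Omega$ has locally finite perimeter, with perimeter measure $\mu$ and inner normal $N$, and that $\omega=k\mu$ in $W$. Then for $\mu$-a.e.\ $x\in W$,
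$$s^{-1}g(x+sy)\to k(x)\,(y\cdot N(x))_+\quad\text{in $L^1_{loc}(dy)$ as $s\to0$.}$$
\end{lemma}

\begin{proof}
Let $x$ be a point of the reduced boundary which is a Lebesgue point of $k$. By De Giorgi's theorem, $(\Omega-x)/s$ converges locally in measure to $\{y\cdot N(x)>0\}$, and the Laplacians of the functions $s^{-1}g(x+s\,\cdot)$ converge weakly to $k(x)\HH^n|_{N(x)^\perp}$. By \eqref{eqg1} these subharmonic functions are locally uniformly bounded, hence precompact in $L^1_{loc}$. If $w$ is a limit, then $w-k(x)(y\cdot N(x))_+$ is harmonic in $\R^{n+1}$ and vanishes in a half-space. So it is zero.
\end{proof}

\subsection{Zero sets of harmonic polynomials}\label{secpoly}

The critical set of a non-constant harmonic function $H$ in a ball is $\HH^n$-null. Indeed, at each critical point some derivative $\partial^\alpha H$ has zero gradient and non-zero Hessian. A non-zero symmetric matrix with zero trace has rank at least $2$, so the critical set is covered by countably many $(n-1)$-dimensional manifolds. By the definition of $\HH^n$ we deduce:
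\begin{equation}\label{eqcrit}
\begin{gathered}
\text{for each $\ve>0$, every compact subset of $\{\nabla H=0\}$ is covered}\\
\text{by finitely many balls $D_i$ with $\textstyle\sum_ir(D_i)^n<\ve$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lempoly}
If $Q\in\PP_d$, then $\HH^n(Z_Q\cap B)\le C(n,d)\,r(B)^n$ and $\HH^n(Z_Q\cap\partial B)=0$ for every ball $B$. If $Q_j\to Q$ in $\PP_d$, then $Z_{Q_j}\to Z_Q$ locally in Hausdorff distance, and $\HH^n|_{Z_{Q_j}}\rightharpoonup\HH^n|_{Z_Q}$.
\end{lemma}

\begin{proof}
The upper bound follows from Crofton's formula. If $\HH^n(Z_Q\cap\partial B)>0$, then $Q=0$ on $\partial B$ by analyticity, and so $Q\equiv0$. Hausdorff convergence holds because $Q$ changes sign near each of its zeros. Weak convergence holds off the critical set of $Q$ by the implicit function theorem. By \eqref{eqcrit} and the upper bound, no mass accumulates on the critical set.
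\end{proof}

\subsection{NTA and chord-arc domains}\label{secnta}

We use the definitions of NTA and Reifenberg flat domains in \cite{JK} and \cite[Section 2.3]{PT}. A chord-arc domain is an NTA domain with AD regular boundary. In this subsection $\Omega^\pm$ are as in Theorem \ref{teo1}, with Green functions $g^\pm$. By \cite{JK}, the measures $\omega^\pm$ are doubling, with support $\Sigma=\partial\Omega^+=\partial\Omega^-$.

We need the boundary Harnack principle in the following form. There is $L\geq4$ such that, if $B$ is a small ball centered in $\Sigma$ and $W$ is a bounded harmonic function in $\Omega^\pm\cap LB$ which vanishes continuously on $\Sigma\cap LB$, then
\begin{equation}\label{eqbhp}
|W|\lesssim\Big(\sup_{\Omega^\pm\cap LB}|W|\Big)\,\frac{r(B)^{n-1}g^\pm}{\omega^\pm(B)}\quad\text{in }\Omega^\pm\cap2B.
\end{equation}
To get this, bound $|W|/\sup|W|$ by the harmonic measure of $\partial(LB)$ in $\Omega^\pm\cap LB$. Then compare the latter with $g^\pm$ by \cite[Theorem 1]{Ai}, and recall that $g^\pm\approx r(B)^{1-n}\omega^\pm(B)$ at a corkscrew point of $B$ \cite{JK}.

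Given balls $B_j=B(x_j,r_j)$ with $x_j\in\Sigma$ and $r_j\to0$, put
$$\Omega_j^\pm=\frac{\Omega^\pm-x_j}{r_j},\qquad\Sigma_j=\partial\Omega_j^\pm,\qquad u_j^\pm(y)=\frac{r_j^{n-1}g^\pm(x_j+r_jy)}{\omega^\pm(B_j)}.$$

\begin{theorem}[{\cite[Theorems 4.1 and 4.2]{KT06}, \cite[Lemma 3.7]{KT99}}]\label{teoblow}
Along a subsequence, $\Sigma_j$ converges locally in Hausdorff distance to the common boundary $\Sigma_\infty$ of two complementary unbounded NTA domains $\Omega^\pm_\infty$, and $u_j^\pm\to u_\infty^\pm$ locally uniformly. The function $u^\pm_\infty$ is continuous, is positive and harmonic in $\Omega_\infty^\pm$, and vanishes elsewhere. These properties determine $u^\pm_\infty$ up to a constant factor.
\end{theorem}

We call such a subsequence a \emph{convergent blowup sequence}.

If $\Sigma$ is AD regular, then $\sigma$ is the perimeter measure of $\Omega^\pm$, and $\omega^\pm\in A_\infty(\sigma)$ by \cite{DJ}, \cite{Se}. We will then use the following result, in which $\NN F(x)=\sup\{|F(y)|:y\in O,\ |y-x|<2\dist(y,\partial O)\}$ and $\nabla_t$ is the tangential gradient.

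\begin{theorem}[{\cite[Theorem 1.2 and Lemma 1.3]{MT}}]\label{teoreg}
Let $O$ be a bounded chord-arc domain, and let $q>1$ be close enough to $1$. If $f$ is Lipschitz on $\partial O$ and $V$ solves the Dirichlet problem with data $f$, then
$$\|\NN(\nabla V)\|_{L^q(\partial O)}\lesssim\inf_\gamma\|\gamma\|_{L^q(\partial O)}.$$
The infimum is over all $\gamma\geq0$ with $|f(x)-f(y)|\le|x-y|(\gamma(x)+\gamma(y))$ for a.e.\ $x,y\in\partial O$. If the exterior of $O$ is also a chord-arc domain, the infimum is comparable to $\|\nabla_tf\|_{L^q(\partial O)}$.
\end{theorem}

Suppose that $\Sigma$ is AD regular. Let $O^+=\Omega^+$, and let $O^-$ be the intersection of $\Omega^-$ with a fixed large ball. Extend a Lipschitz function $f$ on $\Sigma$ by zero to the outer sphere of $O^-$. If $\gamma$ is as above for $f$ on $\Sigma$, then $(\gamma+C|f|)\chi_\Sigma$ serves on $\partial O^-$. So the solution $V$ in either $O^+$ or $O^-$ satisfies
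\begin{equation}\label{eqreg}
\sup|V|\le\sup|f|,\qquad\|\NN(\nabla V)\|_{L^q(\sigma)}\lesssim\|\nabla_tf\|_{L^q(\sigma)}+\|f\|_{L^q(\sigma)}.
\end{equation}

\subsection{The space VMO and the coefficients $\osc(B)$}

For a doubling measure $\mu$, the condition $f\in\vmo(\mu)$ means $\|f\|_{*,\mu}=0$.

\begin{lemma}\label{lemvmo}
Suppose that $\omega^+$ is doubling and $\omega^+\ll\omega^-\ll\omega^+$. Let $\eta_*=\lim_{\rho\to0}\sup_{r(B)\le\rho}\osc(B)$. If $\|\log h\|_{*,\omega^+}$ is small enough, then $\eta_*\lesssim\|\log h\|_{*,\omega^+}$, with constants depending on the doubling constant. Conversely, if $\omega^-\in A_\infty(\omega^+)$ and $\eta_*=0$, then $\log h\in\vmo(\omega^+)$.
\end{lemma}

\begin{proof}
Let $\ve>\|\log h\|_{*,\omega^+}$ and $w=h\exp(-m_{\omega^+,B}\log h)$. For small balls, the John--Nirenberg inequality gives $\fint_B\exp(|\log w|/(C\ve))\,d\omega^+\le2$. If $C\ve\le1$, convexity yields $\fint_B|w-1|\,d\omega^+\le C\ve$. Since $m_{\omega^+,B}w\geq1$ by Jensen's inequality, $\osc(B)\le2C\ve$.

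For the converse, let $w=h/m_{\omega^+,B}h$. The $A_\infty$ condition gives $\fint_B|\log w|^2\,d\omega^+\lesssim1$. The set $\{|w-1|>1/2\}\cap B$ has measure at most $2\osc(B)\,\omega^+(B)$, and $|\log w|\le2|w-1|$ in the rest of $B$. Hence $\fint_B|\log w|\,d\omega^+\lesssim\osc(B)^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{teo2}}\label{sec3}

We work under the hypotheses of Theorem \ref{teo2} and write $R=r(B_0)$. The constant $\eta_0$ will be reduced finitely many times. A ball is \emph{admissible} if it is centered in $\Sigma$ and contained in $100B_0$. For such a ball $\omega^\pm(B)>0$, because $\eta<2$, and
\begin{equation}\label{eqratio}
\Big|\frac{\omega^+(F)}{\omega^+(B)}-\frac{\omega^-(F)}{\omega^-(B)}\Big|\le\eta\quad\text{for all Borel sets }F\subset B.
\end{equation}
Until the end of Lemma \ref{lemgrowth}, constants depend only on $n$ unless indicated.

\subsection{The size of the Green functions}

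The next estimate is usually derived from the capacity density condition. Here it follows from \eqref{eqratio} alone.

\begin{lemma}\label{lemsize}
If $\eta\le2^{-n-3}$, every admissible ball $B$ satisfies
$$\sup_{\frac34B}g^\pm\le\sup_{\frac34B}\wh g^\pm_B\lesssim r(B)^{1-n}\omega^\pm(B).$$
\end{lemma}

\begin{proof}
For an admissible ball $B=B(x,r)$ let $\theta(B)=r^{1-n}\omega^+(B)/\wh g^+_B(x)$. By \eqref{eqg1} and symmetry, it is enough to prove $\theta(B)\gtrsim1$. If $y\in\Sigma\cap\frac14B$ and $B'=B(y,r/2)$, then
\begin{equation}\label{eqhat}
\wh g^+_{B'}(y)=\wh g_B^+(y)-U(\omega^+|_{B\setminus B'})(y)\geq\wh g^+_B(y)-C\theta(B)\,\wh g^+_B(x).
\end{equation}

Suppose that $\theta(B)\le c_0$, with $c_0$ small. By \eqref{eqg1}, $|\Omega^-\cap\frac34B|\le|\frac34B\setminus\Omega^+|\lesssim c_0|B|$. In particular $|\frac34B\setminus\Omega^-|\approx|B|$, so \eqref{eqg1} gives $g^-\lesssim r^{1-n}\omega^-(B)$ in $\frac34B$. As $g^-=0$ a.e.\ outside $\Omega^-$, \eqref{eqg2} yields $\omega^-(\frac12B)\lesssim c_0\,\omega^-(B)$. By \eqref{eqratio},
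$$\omega^+(\tfrac12B)\le(Cc_0+\eta)\,\omega^+(B)\le2^{-n-2}\omega^+(B).$$
Together with \eqref{eqhat} for $y=x$, this gives $\theta(\frac12B)\le\frac18(1-Cc_0)^{-1}\theta(B)\le c_0$. Iterating, we obtain
\begin{equation}\label{eqfast}
\theta(B(x,r))\le c_0\quad\Longrightarrow\quad\omega^+(B(x,t))=O(t^{n+2})\ \text{ as }t\to0.
\end{equation}

If $\theta(B)$ is smaller than a suitable dimensional constant, then \eqref{eqhat} and Harnack's inequality give $\theta(B(y,r/2))\le c_0$ for all $y\in\Sigma\cap\frac14B$. By \eqref{eqfast}, $\omega^+(B(y,t))=o(t^{n+1})$ at all these points. The set where a Radon measure in $\R^{n+1}$ has this decay is null for that measure. Hence $\omega^+(\frac14B)=0$, a contradiction.
\end{proof}

\subsection{The doubling property of $\omega^\pm$}

For an admissible ball $B=B(x,r)$ we introduce the normalized objects
$$\Sigma_B=\frac{\Sigma-x}r,\quad\sigma_B=\HH^n|_{\Sigma_B},\quad u_B^\pm(y)=\frac{r^{n-1}g^\pm(x+ry)}{\omega^\pm(B)},\quad\omega_B^\pm(F)=\frac{\omega^\pm(x+rF)}{\omega^\pm(B)},$$
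and we set
$$v_B=u_B^+-u_B^-,\qquad\nu_B=(\omega_B^+-\omega_B^-)|_\BB,\qquad H_B=v_B+U\nu_B.$$
Then $|v_B|=u_B^++u_B^-$ a.e., and $H_B$ is harmonic in $\BB$. By the hypothesis and Lemma \ref{lemsize},
\begin{equation}\label{eqbasic}
\|\nu_B\|\le\eta,\qquad\|v_B-H_B\|_{L^1(\BB)}\lesssim\eta,\qquad\sup_{\frac34\BB}\,(u_B^++u_B^-+|H_B|)\lesssim1.
\end{equation}
Put $m_B(t)=t^{1-n}\omega_B^+(t\BB)$ and $M_B(t)=\fint_{t\BB}|H_B|$. Apply \eqref{eqg2} to $tB$ and Lemma \ref{lemsize} to $2tB$. Using \eqref{eqratio} and \eqref{eqbasic}, we get, for $0<t\le1/2$,
\begin{equation}\label{eqmM}
m_B(t/2)\le CM_B(t)+C(t)\eta,\qquad M_B(t)\le Cm_B(2t)+C(t)\eta.
\end{equation}

\begin{lemma}\label{lemgrowth}
There are an integer $d\geq1$ and $\lambda\in(0,1/100)$, depending on $n$ and $K$, such that the following holds if $\eta$ is small enough. For $x\in\Sigma\cap B_0$ and $j\geq0$, the ball $B=B(x,50\lambda^jR)$ satisfies
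\begin{equation}\label{eqgrowth}
\omega^+(\lambda B)\geq\lambda^{n+d-1/2}\,\omega^+(B),\qquad\text{that is,}\qquad m_B(\lambda)\geq\lambda^{d+1/2}.
\end{equation}
\end{lemma}

\begin{proof}
First let $j=0$. Then $B_0\subset\frac1{25}B$ and $B\subset100B_0$, so $m_B(1/25)\geq1/K$. By \eqref{eqmM}, $M_B(2/25)\gtrsim1/K$ if $\eta$ is small. Let $I(t)=(\fint_{t\BB}H_B^2)^{1/2}$. The expansion in spherical harmonics shows that $\log I(t)$ is convex in $\log t$. Since $I(2/25)\gtrsim1/K$ and $I(1/2)\lesssim1$, there is $d=d(n,K)$ with $I(t)\geq c(n,K)t^d$ for $t\le2/25$. Also $M_B(t)\gtrsim I(t/2)$ by the mean value property. Hence \eqref{eqmM} gives
$$m_B(\lambda)\geq c(n,K)\lambda^d-C(\lambda)\eta.$$
This implies \eqref{eqgrowth} if first $\lambda$ and then $\eta$ are small enough.

Now suppose that an admissible ball $B$ satisfies \eqref{eqgrowth}. We show that $\lambda B$ does too. Let $P$ be the Taylor polynomial of degree $d$ of $H_B$ at $0$, so that $|H_B-P|\le C(d)|y|^{d+1}$ in $\frac12\BB$. Since $P$ has degree at most $d$,
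$$\fint_{2\lambda\BB}|P|\le C(d)\lambda^{-d}\fint_{\frac12\lambda^2\BB}|P|.$$
Using \eqref{eqmM} with $t=2\lambda$ and with $t=\lambda^2/2$, we obtain
\begin{align*}
m_B(\lambda)&\le C(d)\lambda^{-d}\big(M_B(\lambda^2/2)+\lambda^{2d+2}\big)+C(d)\lambda^{d+1}+C(\lambda)\eta\\
&\le C(d)\lambda^{-d}m_B(\lambda^2)+C(d)\lambda^{d+1}+C(d,\lambda)\eta.
\end{align*}
Take $\lambda$ with $C(d)\lambda^{1/2}\le1/4$, and then $\eta$ with $C(d,\lambda)\eta\le\lambda^{d+1/2}/4$. By \eqref{eqgrowth}, the last two terms add up to at most $m_B(\lambda)/2$. Therefore $m_{\lambda B}(\lambda)=m_B(\lambda^2)/m_B(\lambda)\geq\lambda^{d+1/2}$.
\end{proof}

From now on $K$ enters only through \eqref{eqgrowth}, and constants may depend on $n,d,\lambda$. Let $\cB$ be the family of balls centered in $\Sigma$ and contained in $B_0$. For $B\in\cB$,
\begin{equation}\label{eqdoub}
\omega^\pm(B)\lesssim\omega^\pm(\tfrac12B),\qquad|\Omega^\pm\cap B|\gtrsim|B|.
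\end{equation}
The first estimate follows from Lemma \ref{lemgrowth} for $\omega^+$, and then from \eqref{eqratio} for $\omega^-$. The second follows from the first, \eqref{eqg2} and Lemma \ref{lemsize}.

Thus, if $B\in\cB$ and $D\subset\BB$ is a ball centered in $\Sigma_B$, then $v_B$ takes each sign on a fixed proportion of $D$. It follows that $|b|\lesssim\fint_D|v_B-b|$ for every $b\in\R$, and so
\begin{equation}\label{eqconst}
\fint_D|v_B|\lesssim\inf_{b\in\R}\fint_D|v_B-b|.
\end{equation}
Take $D=\frac12\BB$. The left hand side is $\gtrsim1$, by \eqref{eqg2} and \eqref{eqdoub}. Hence, for small $\eta$ and suitable $c,C>0$, all the functions $H_B$ with $B\in\cB$ belong to
$$\cF=\Big\{H\text{ harmonic in }\tfrac34\BB:\ |H|\le C,\ \ \inf_b\fint_{\frac12\BB}|H-b|\geq c\Big\}.$$
This family is compact for locally uniform convergence and contains no constant function.

\begin{lemma}\label{lemtaylor}
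Let $B\in\cB$, and let $P_B$ be the Taylor polynomial of degree $d$ of $H_B$ at $0$. Then
$$\sup_{\frac12\BB}\big(|H_B-P_B|+|\nabla H_B-\nabla P_B|\big)\lesssim\eta+(r(B)/R)^{1/2}.$$
\end{lemma}

\begin{proof}
It suffices to bound $e(B)=\sup_{\frac12\BB}|\nabla^{d+1}H_B|$. By \eqref{eqbasic}, $e\lesssim1$ for all admissible balls. Let $x$ be the center of $B$, $B^j=B(x,50\lambda^jR)$, and $\lambda^2\le t\le\lambda$. We have $u^\pm_{tB^j}(y)=t^{n-1}u^\pm_{B^j}(ty)/\omega^\pm_{B^j}(t\BB)$. The two numbers $\omega^\pm_{B^j}(t\BB)$ are $\gtrsim1$ and differ by at most $\eta$. So \eqref{eqbasic} gives
$$\big\|H_{tB^j}-m_{B^j}(t)^{-1}H_{B^j}(t\,\cdot)\big\|_{L^1(\BB)}\lesssim\eta,\quad\text{and hence}\quad e(tB^j)\le\frac{t^{d+1}}{m_{B^j}(t)}\,e(B^j)+C\eta.$$
For $t=\lambda$, \eqref{eqgrowth} yields $e(B^{j+1})\le\lambda^{1/2}e(B^j)+C\eta$. Thus $e(B^j)\lesssim\lambda^{j/2}+\eta$, and the same bound follows for $e(tB^j)$. Either $B$ has the form $tB^j$, or $r(B)\approx R$ and the lemma is trivial.
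\end{proof}

\subsection{The stopping radii}\label{secstop}

Fix $B\in\cB$ and write $v,\nu,H$ for $v_B,\nu_B,H_B$. For $x\in\R^{n+1}$ and $s\geq0$ let
$$\Phi(x,s)=\sup_{t>s}\frac{|\nu|(B(x,t))}{t^n}+\sup_{t>s}|\RR_t\nu(x)|,\qquad\Phi(x)=\Phi(x,0)=\MM_n\nu(x)+\RR_*\nu(x).$$
The function $\Phi(x,\cdot)$ is non-increasing and right continuous, and $\Phi(x,s)\le2\eta s^{-n}$. If $|x-y|\le s<t$, then $B(x,t)\subset B(y,2t)$ and
$$|\RR_t\nu(x)-\RR_{3t}\nu(y)|\lesssim\frac{|\nu|(B(y,4t))}{t^n}+\int_{|z-y|>3t}\frac{t\,d|\nu|(z)}{|z-y|^{n+1}}\lesssim\MM_n\nu(y).$$
Therefore
\begin{equation}\label{eqmove}
\Phi(x,s)\lesssim\Phi(y)\quad\text{if }|x-y|\le s.
\end{equation}

\begin{lemma}\label{lemaffine}
Let $x\in\Sigma_B\cap\frac12\BB$ and $0<s\le1/8$.
\begin{itemize}
\item[(a)] There is an affine function $\ell$ with $\nabla\ell=\nabla H(x)$ and $\fint_{B(x,s)}|v-\ell|\lesssim s\,(\Phi(x,s)+s)$.
\item[(b)] $\omega_B^\pm(B(x,s))\lesssim(1+\Phi(x,s))\,s^n$.
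\item[(c)] There is $c_1>0$ such that, if $y\in\Sigma_B$, $0<|x-y|\le1/16$ and $\Phi(x,|x-y|)+|x-y|\le c_1|\nabla H(x)|$, then
$$|\nabla H(x)\cdot(y-x)|\le\tfrac12|\nabla H(x)|\,|y-x|.$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $v=H-U\nu_1-U\nu_2$, where $\nu_1$ is the restriction of $\nu$ to $\overline{B(x,2s)}$. In $B(x,s)$ the function $H$ is within $Cs^2$ of its tangent affine function at $x$. Next,
$$\fint_{B(x,s)}|U\nu_1|\lesssim s^{1-n}\|\nu_1\|\lesssim s\,\Phi(x,s).$$
Finally, $\nabla\mathcal E$ is a multiple of the Riesz kernel, so in $B(x,s)$
$$|\nabla U\nu_2|\lesssim|\RR_{2s}\nu(x)|+\int_{|z-x|>2s}\frac{s\,d|\nu|(z)}{|z-x|^{n+1}}\lesssim\Phi(x,s).$$
So we may take $\ell(y)=H(x)-U\nu_2(x)+\nabla H(x)\cdot(y-x)$.

(b) By (a) and \eqref{eqconst}, $\fint_{B(x,s)}|v|\lesssim s(1+\Phi(x,s))$. Now use \eqref{eqg2} and \eqref{eqdoub}.

(c) Let $s=2|x-y|$, $a=|\nabla H(x)|$, and let $\ell$ be as in (a), so that $\fint_{B(x,s)}|v-\ell|\lesssim c_1as$. Suppose that $|\ell(z)|>as/8$ for some $z\in\{x,y\}$. In $B(z,s/16)\subset B(x,s)$ the function $\ell$ has constant sign and $|\ell|>as/16$. By \eqref{eqdoub}, $v$ has the opposite sign on a fixed proportion of this ball. So $\fint_{B(x,s)}|v-\ell|\gtrsim as$, which is impossible if $c_1$ is small. Hence $|\ell(y)-\ell(x)|\le as/4$, as required.
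\end{proof}

Given $\tau>0$, the \emph{stopping radius} at $x$ is
$$\rho(x)=\inf\{s>0:\Phi(x,s)\le\tau\}.$$
Then $\Phi(x,\rho(x))\le\tau$ and $\rho(x)\le(2\eta/\tau)^{1/n}$. If $\rho(x)>0$, then $\Phi(x,\rho(x)/2)>\tau$. So by \eqref{eqmove}, for some $c_2=c_2(n)>0$,
\begin{equation}\label{eqstop}
B(x,\rho(x)/2)\subset\{\Phi>c_2\tau\}.
\end{equation}

\subsection{Covering $\Sigma$ by Lipschitz graphs}

The following lemma is the main step of the proof.

\begin{lemma}\label{keylemma}
For each $\ve\in(0,2^{-n}]$ there is $J=J(\ve)$ such that the following holds if $\eta$ is small enough, depending on $\ve$. For every $B\in\cB$ there are Lipschitz graphs $\Gamma_1,\dots,\Gamma_J$ and countably many balls $B_i$ centered in $\Sigma\cap\frac12B$ such that
$$\Sigma\cap\tfrac12B\subset\bigcup_{l=1}^J\Gamma_l\cup\bigcup_i\tfrac12B_i,\qquad\sum_ir(B_i)^n\le\ve\,r(B)^n.$$
In particular $B_i\subset B$, and so $B_i\in\cB$.
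\end{lemma}

\begin{proof}
We work in the normalized coordinates. By \eqref{eqcrit}, for each $H_0\in\cF$ there are finitely many balls $D_i$ with $\sum_i(4r(D_i))^n\le\ve/2$ such that $|\nabla H_0|$ is bounded below on $\frac12\overline\BB\setminus\bigcup_iD_i$. The same balls serve for all functions in a neighborhood of $H_0$. Since $\cF$ is compact, the lower bound may be taken to be a constant $\kappa=\kappa(\ve)\in(0,1)$ valid for all of $\cF$. Take these balls for $H$. Discard those which miss $\Sigma_B\cap\frac12\BB$, and replace each of the others by a ball four times larger, centered at a point of $D_i\cap\Sigma_B\cap\frac12\BB$. It remains to cover
$$F=\{x\in\Sigma_B\cap\tfrac12\BB:|\nabla H(x)|\geq\kappa\}.$$

Let $\tau=c_3\kappa$, with $c_3\le\min(c_1/2,1/16)$ small. Split $F$ into $J\lesssim\tau^{-n-1}$ sets $F_l$ of diameter at most $\tau$, and fix $l$. Since $|\nabla^2H|\lesssim1$ in $\frac12\BB$, \eqref{equnit} provides a unit vector $e$ such that
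$$\Big|\frac{\nabla H(x)}{|\nabla H(x)|}-e\Big|\le\frac14\quad\text{for all }x\in F_l.$$
Let $\rho$ be the stopping radius for this $\tau$, and let $G_l=\{x\in F_l:\rho(x)=0\}$. By the $5r$-covering theorem there are points $x_i\in F_l\setminus G_l$ such that the balls $B(x_i,\rho(x_i))$ are disjoint and the balls $B(x_i,5\rho(x_i))$ cover $F_l\setminus G_l$.

Any two distinct points of $G_l\cup\{x_i\}_i$ can be labeled $x,y$ so that $|x-y|\geq\rho(x)$. This is clear if one of them is in $G_l$, and otherwise it follows from the disjointness of the balls. Then
$$\Phi(x,|x-y|)+|x-y|\le2\tau\le c_1|\nabla H(x)|,$$
and Lemma \ref{lemaffine}(c) gives $|e\cdot(y-x)|\le\frac34|y-x|$. Thus $G_l\cup\{x_i\}_i$ is contained in a Lipschitz graph $\Gamma_l$ over $e^\perp$.

The balls $B(x_i,\rho(x_i)/2)$ are disjoint and centered in $\Gamma_l$. By \eqref{eqstop} and Theorem \ref{teocz} for $E=\Gamma_l$,
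$$\sum_i\rho(x_i)^n\lesssim\sum_i\HH^n\big(\Gamma_l\cap B(x_i,\rho(x_i)/2)\big)\le\HH^n\big(\Gamma_l\cap\{\Phi>c_2\tau\}\big)\lesssim\frac\eta\tau.$$
We add the balls $B(x_i,10\rho(x_i))$, for all $l$, to our family. The $n$-th powers of their radii add up to at most $CJ\eta/\tau$, which is less than $\ve/2$ if $\eta$ is small.
\end{proof}

\begin{lemma}\label{lemad}
Both $\Omega^+$ and $\Omega^-$ have locally finite perimeter in $B_0$, with perimeter measure $\sigma$ and opposite inner normals. For $B\in\cB$ we have $\sigma(\frac12B)\approx r(B)^n$, and $\sigma(\Gamma\cap\frac12B)\gtrsim r(B)^n$ for some Lipschitz graph $\Gamma$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{keylemma} with $\ve=2^{-n}$ to $B$, then to each $B_i$, and so on. The balls $B'$ of generation $j$ satisfy $\sum r(B')^n\le2^{-nj}r(B)^n$. So the points which lie in balls of all generations form an $\HH^n$-null set. Every other point of $\Sigma\cap\frac12B$ lies in $B'\cap\Gamma$, for some ball $B'$ of the construction and one of its $J$ graphs $\Gamma$. Hence
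$$\sigma(\tfrac12B)\lesssim J\sum_{j\geq0}2^{-nj}r(B)^n\lesssim r(B)^n.$$

Near a point of $B_0\setminus\Sigma$ the function $g^\pm$ is harmonic and non-negative, so it is positive or identically zero. Thus $\Omega^\pm$ has density $0$ or $1$ at that point. Together with \eqref{eqdoub}, this shows that $\Sigma$ is the measure theoretic boundary of $\Omega^\pm$ in $B_0$. The assertion on the perimeter follows from Federer's criterion and the structure theorem. The normals are opposite because the domains are disjoint. The relative isoperimetric inequality and \eqref{eqdoub} give $\sigma(\frac12B)\gtrsim r(B)^n$.

Now apply Lemma \ref{keylemma} again, with $\ve$ so small that the bounds just proved give $\sum_i\sigma(\frac12B_i)\le\frac12\sigma(\frac12B)$. One of the graphs then satisfies $\sigma(\Gamma_l\cap\frac12B)\geq\sigma(\frac12B)/(2J)$.
\end{proof}

Let $\cB'$ be the family of balls $B$ with $2B\in\cB$. For $B\in\cB'$, the set $E=(\Sigma\cap B)\cup\partial B$ is AD regular with big pieces of Lipschitz graphs, with uniform constants. The upper bound is clear from Lemma \ref{lemad}. For the big pieces, let $D$ be a ball centered in $E$. If $\frac12D$ meets $\partial B$ we use a piece of the sphere. Otherwise $\frac12D\subset B$, so $D\in\cB$ and Lemma \ref{lemad} applies. Consequently,
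\begin{equation}\label{eqczB}
\text{the estimates of Theorem \ref{teocz} hold for $\mu=\sigma_B|_\BB$, uniformly in $B\in\cB'$.}
\end{equation}

\subsection{The Poisson kernels}

We now stop at a level proportional to $\eta$. Write $\Theta^\pm(B)=\omega^\pm(B)/r(B)^n$.

\begin{lemma}\label{lemstop2}
There is $C_1\geq2$ such that the following holds whenever $2\cdot80^n\le A\le1/\eta$. For each $B\in\cB'$ there are a Borel set $G\subset\Sigma_B\cap\frac12\BB$ and balls $D_i$ centered in $\Sigma_B$, with $2D_i\subset\BB$, such that $\Sigma_B\cap\frac12\BB\subset G\cup\bigcup_i\frac12D_i$ and
\begin{gather}
\omega_B^\pm|_G\le C_1\sigma_B,\qquad|\nu_B|\big|_G\le C_1A\eta\,\sigma_B,\label{eqgood}\\
\omega_B^\pm(D_i)\le C_1r(D_i)^n,\qquad|\nu_B|(D_i)\le A\eta\,r(D_i)^n,\qquad\sum_ir(D_i)^n\le C_1/A.\label{eqbad}
\end{gather}
\end{lemma}

\begin{proof}
Let $\rho$ be the stopping radius for $\tau=A\eta\le1$. Then $\rho\le1/80$. Put $G=\{x\in\Sigma_B\cap\frac12\BB:\rho(x)=0\}$. For $x\in G$ and $s\le1/8$ we have $|\nu_B|(B(x,s))\le\tau s^n$, and $\omega^\pm_B(B(x,s))\lesssim s^n$ by Lemma \ref{lemaffine}(b). These density bounds imply \eqref{eqgood}.

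Choose disjoint balls $B(x_i,\rho(x_i))$, centered in $(\Sigma_B\cap\frac12\BB)\setminus G$, whose fivefold dilates cover this set. Put $D_i=B(x_i,10\rho(x_i))$. The first two estimates in \eqref{eqbad} follow from $\Phi(x_i,\rho(x_i))\le\tau$ and Lemma \ref{lemaffine}(b). By Lemma \ref{lemad}, \eqref{eqstop} and \eqref{eqczB},
\[\sum_ir(D_i)^n\lesssim\sigma_B\big(\BB\cap\{\Phi>c_2\tau\}\big)\lesssim\eta/\tau=1/A.\qedhere\]
\end{proof}

In the original coordinates each $D_i$ becomes a ball $B_i\in\cB'$, so the lemma can be iterated. From here on, implicit constants may also depend on $p$.

\begin{lemma}\label{lemrh}
The measures $\omega^+,\omega^-,\sigma$ are mutually absolutely continuous in $B_0$, and
\begin{equation}\label{eqrh}
\int_{\frac12B}(k^\pm)^p\,d\sigma\lesssim\Theta^\pm(B)^p\,r(B)^n\quad\text{for all }B\in\cB'.
\end{equation}
\end{lemma}

\begin{proof}
Iterate Lemma \ref{lemstop2} from $B$, with a fixed $A\geq2C_1^{p+1}$. The balls $B'$ of generation $j$ satisfy $\Theta^\pm(B')\le C_1^j\Theta^\pm(B)$ and $\sum r(B')^n\le(C_1/A)^jr(B)^n$. If $E_j$ is the union of the balls $\frac12B'$ of generation $j$, then
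$$\sigma(E_j)\lesssim(C_1/A)^jr(B)^n,\qquad\omega^\pm(E_j)\le(C_1^2/A)^j\omega^\pm(B)\le2^{-j}\omega^\pm(B).$$
The set $(\Sigma\cap\frac12B)\setminus E_j$ is covered by the sets $G$ of the earlier generations. On it, \eqref{eqgood} gives $\omega^\pm\le C_1^j\Theta^\pm(B)\,\sigma$. It follows that $\omega^\pm\ll\sigma$ in $\frac12B$ and
$$\sigma\big(\{x\in\tfrac12B:k^\pm(x)>C_1^j\Theta^\pm(B)\}\big)\lesssim(2C_1^p)^{-j}r(B)^n.$$
Summing over $j$ gives \eqref{eqrh}.

By \eqref{eqrh}, H\"older's inequality and \eqref{eqdoub}, $\sigma(\frac12B\cap\{k^\pm>0\})\gtrsim\sigma(\frac12B)$ for all $B\in\cB'$. By the Lebesgue density theorem, $k^\pm>0$ $\sigma$-a.e.\ in $B_0$.
\end{proof}

Write $k_B^\pm=d\omega_B^\pm/d\sigma_B$ and $f_B=k_B^+-k_B^-$, so that $\nu_B=f_B\,\sigma_B|_\BB$.

\begin{lemma}\label{lemlinear}
For all $B\in\cB'$ we have $\int_{\frac12\BB}|f_B|^p\,d\sigma_B\lesssim\eta^p$.
\end{lemma}

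\begin{proof}
Let $X$ be the supremum of these integrals over $B\in\cB'$. It is finite by \eqref{eqrh}. Apply Lemma \ref{lemstop2} to $B$, with a new value of $A$ to be chosen. In $D_i$,
$$f_B=\omega_B^+(D_i)\Big(\frac{k_B^+}{\omega_B^+(D_i)}-\frac{k_B^-}{\omega_B^-(D_i)}\Big)+\nu_B(D_i)\,\frac{k_B^-}{\omega_B^-(D_i)}.$$
After the change of variables which maps $D_i$ to $\BB$, the function $k_B^\pm/\omega_B^\pm(D_i)$ becomes $r(D_i)^{-n}k^\pm_{B_i}$. So \eqref{eqbad} and \eqref{eqrh} give
$$\int_{\frac12D_i}|f_B|^p\,d\sigma_B\lesssim\big(X+(A\eta)^p\big)\,r(D_i)^n.$$
On $G$ we have $|f_B|\le C_1A\eta$. Summing, and taking the supremum over $B$, we get
$$X\le C(A\eta)^p+CA^{-1}X,$$
with $C$ independent of $A$. Fix $A\geq2C$ and absorb the last term.
\end{proof}

\subsection{End of the proof of Theorem \ref{teo2}}

All the assertions except (c) follow from \eqref{eqdoub} and Lemmas \ref{lemad} and \ref{lemrh}. To prove (c), let first $B\in\cB'$, with $\Phi$ as in Section \ref{secstop}. By Lemmas \ref{lempoint} and \ref{lemad}, for $\sigma_B$-a.e.\ $x\in\frac12\BB$ the functions $s^{-1}v_B(x+s\,\cdot)$ converge in $L^1(\BB)$ to the function $w$ given by
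$$w(y)=k_B^\pm(x)\,N(x)\cdot y\quad\text{if }\pm N(x)\cdot y>0.$$
Letting $s\to0$ in Lemma \ref{lemaffine}(a), we find $\inf_b\fint_\BB|w(y)-b-\nabla H_B(x)\cdot y|\,dy\lesssim\Phi(x)$. The gradient of an affine function is controlled by its $L^1$ norm on a half-ball. Hence
$$|k_B^\pm(x)N(x)-\nabla H_B(x)|\lesssim\Phi(x).$$
The part of $\nu_B$ outside $\frac12\BB$ contributes at most $C\eta$ to $\Phi$ on $\frac14\BB$. By \eqref{eqczB} and Lemma \ref{lemlinear}, the contribution of the remaining part has $L^p(\sigma_B|_\BB)$ norm at most $C\eta$. With Lemma \ref{lemtaylor}, we conclude that
\begin{equation}\label{eqfinal}
\Big(\int_{\frac14\BB}|k_B^\pm N-\nabla P_B|^p\,d\sigma_B\Big)^{1/p}\lesssim\eta+(r(B)/R)^{1/2}\quad\text{for all }B\in\cB'.
\end{equation}

Now let $B=B(x,r)$ be centered in $\Sigma$ with $8B\subset B_0$, and apply \eqref{eqfinal} to $4B$. The numbers $a^\pm=\fint_{\frac14\BB}k^\pm_{4B}\,d\sigma_{4B}$ satisfy $a^\pm\approx1$ and $|a^+-a^-|\lesssim\eta$. Moreover $k^\pm(x+4ry)/m_{\sigma,B}k^\pm=k^\pm_{4B}(y)/a^\pm$. So (c) holds with $P(x+4ry)=4rP_{4B}(y)/a^+$.\qed

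\subsection{Proof of Corollary \ref{coro1}}

Let $x\in\Sigma\setminus S$. There is $K$ such that $\omega^+(B(x,100R))\le K\omega^+(B(x,R))$ for arbitrarily small $R$, since otherwise $\omega^+(B(x,r))$ would decay faster than every power of $r$. For a small enough such $R$, Theorem \ref{teo2} applies to $B_0=B(x,R)$. By \eqref{eqdoub}, neither $\omega^+$ nor $\omega^-$ vanishes to infinite order at any point of $\Sigma\cap B_0$. So $S$ is closed. Exchanging the two domains, we also see that $S$ is unchanged if it is defined with $\omega^-$. Finally, $\omega^\pm(S)=0$ because $\omega^\pm(B(x,r))=o(r^{n+1})$ for $x\in S$.\qed

\subsection{Proof of Corollary \ref{coro2}}

Let $\eta_*$ be as in Lemma \ref{lemvmo}, and let $K$ be given by the doubling constant of $\omega^+$. If $\eta_1$ is small, then $\eta_*\lesssim\|\log h\|_{*,\omega^+}$ and $\eta_*<\eta_0(n,K,2)$. For any $\eta\in(\eta_*,\eta_0]$, Theorem \ref{teo2} applies to all balls $B_0$ centered in $\Sigma$ with a fixed small radius. As $\Sigma$ is compact, it is AD regular.

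Suppose now that $\Omega^+$ is $\delta$-Reifenberg flat, with $\delta$ small. By \cite[Theorem 4.1]{KT97}, $\omega^+(2B)\le2^{n+1/2}\omega^+(B)$ for all small balls centered in $\Sigma$. So \eqref{eqgrowth} holds with $d=1$ and $\lambda=2^{-7}$. The rest of the proof of Theorem \ref{teo2} then gives (c) with $d=1$, after reducing $\eta_0$ and $\eta_1$ if necessary. Thus, for each small enough ball $B$ there is a constant vector $e$ with
$$\fint_B\Big|\frac{k^+}{m_{\sigma,B}k^+}N-e\Big|\,d\sigma\lesssim\eta.$$
Then $|e|\geq1-C\eta\geq1/2$, and \eqref{equnit} gives $\fint_B\big|N-e/|e|\big|\,d\sigma\lesssim\eta$. Letting $\eta\downarrow\eta_*$ completes the proof.\qed

\section{Proof of (a) $\Rightarrow$ (b) in Theorem \ref{teo1}}\label{sec4}

Assume (a). By Corollary \ref{coro2}, $\Omega^+$ is a chord-arc domain. By Lemma \ref{lemvmo}, $\osc(B)\to0$ uniformly as $r(B)\to0$. So, for each $p$, Theorem \ref{teo2} applies to all small balls $B_0$, with $K$ and $d$ fixed by the doubling constant of $\omega^+$. This gives the reverse H\"older inequality for $k^\pm$ on small balls. It extends to all balls by compactness of $\Sigma$ and doubling. Hence $k^\pm\in B_p(\sigma)$.

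Let $B_j=B(x_j,r_j)$, with $x_j\in\Sigma$ and $r_j\to0$. It suffices to show that the infimum in (b) tends to $0$ along a subsequence. We use Section \ref{sec3} with $B_0=B(x_j,\sqrt{r_j})$, for which we may take $\eta=\eta_j\to0$. In this section the index $j$ refers to the objects normalized at the ball $4B_j$.

The polynomials $P_j$ of Lemma \ref{lemtaylor} are uniformly bounded in $\BB$, so along a subsequence they converge to a harmonic polynomial $P$. By that lemma and \eqref{eqbasic}, both $H_j$ and $v_j$ converge to $P$ in $L^1(\frac12\BB)$. Since $H_j\in\cF$, we have $P\in\PP_d$.

Suppose that $y_j\in\Sigma_j\cap\frac14\BB$ and $y_j\to y$ along a subsequence. By \eqref{eqdoub}, $v_j$ takes each sign on a fixed proportion of every small ball centered at $y_j$. This forces $P(y)=0$. Conversely, let $y\in Z_P\cap\frac14\overline\BB$ and $t<1/4$, and suppose that $B(y,t)$ misses $\Sigma_j$ for infinitely many $j$. For those $j$ the functions $u_j^\pm$ are harmonic in $B(y,t)$, and one of them vanishes there. Then $P$ does not change sign in $B(y,t)$, which contradicts the maximum principle. We have shown that
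$$\sup_{y\in\Sigma_j\cap\frac14\BB}\dist(y,Z_P)+\sup_{y\in Z_P\cap\frac14\BB}\dist(y,\Sigma_j)\to0.$$

Let $\ve>0$. By \eqref{eqcrit} and AD regularity, there are an open set $W$ and $\kappa>0$ such that $\sigma_j(W)\le\ve$ for all $j$ and $|\nabla P|\geq\kappa$ in $\frac14\BB\setminus W$. By \eqref{equnit},
$$\int_{\frac14\BB}|N_j-N_P|\,d\sigma_j\le2\ve+\frac2\kappa\int_{\frac14\BB}|k_j^+N_j-\nabla P|\,d\sigma_j.$$
The last integral tends to $0$ by \eqref{eqfinal}, and $\ve$ is arbitrary. Thus the polynomials $P((\cdot-x_j)/(4r_j))$ show that the infimum in (b) tends to $0$.\qed

\section{Proof of (b) $\Rightarrow$ (c) $\Rightarrow$ (a) in Theorem \ref{teo1}}\label{sec5}

We return to the notation of Section \ref{secnta}. For a blowup sequence we also write $\sigma_j=\HH^n|_{\Sigma_j}$, and $N_j$ is the inner normal of $\Omega_j^+$.

\subsection{The blowups of the surface measure}

\begin{lemma}\label{lemblow}
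Assume either (b) or (c). Then $\Sigma$ is AD regular, and for every convergent blowup sequence there is $P\in\PP_d$ such that
$$\Omega_\infty^\pm=\{\pm P>0\},\qquad\sigma_j\rightharpoonup\sigma_\infty:=\HH^n|_{Z_P},\qquad N_j\sigma_j\rightharpoonup N_P\,\sigma_\infty.$$
\end{lemma}

\begin{proof}
Under (c), the upper AD bound follows from Lemma \ref{lempoly} and the compactness of $\Sigma$. The lower bound follows from the corkscrew conditions.

Fix $T\geq1$. The hypothesis for the balls $TB_j$ provides, after rescaling, polynomials $Q_j\in\PP_d$ for which the quantity in (b) or (c), computed for $\Omega_j^+$ in $T\BB$, tends to $0$. Multiply them by positive constants so that $\|Q_j\|_{L^2(\BB)}=1$. Along a subsequence $Q_j\to Q^T\neq0$. Since $\dist(0,Z_{Q_j})\to0$, we have $Q^T(0)=0$, and so $Q^T\in\PP_d$. By Lemma \ref{lempoly},
\begin{equation}\label{eqsame}
Z_{Q^T}\cap T\BB=\Sigma_\infty\cap T\BB.
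\end{equation}
Let $P$ be a subsequential limit of $Q^T$ as $T\to\infty$. Again $P\in\PP_d$, and $Z_P=\Sigma_\infty$. The sets $\Omega^\pm_\infty$ are connected and $P$ takes both signs. So, replacing $P$ by $-P$ if necessary, $\Omega_\infty^\pm=\{\pm P>0\}$.

It follows that $\chi_{\Omega_j^+}\to\chi_{\{P>0\}}$ in $L^1_{loc}$. Taking gradients gives $N_j\sigma_j\rightharpoonup N_P\sigma_\infty$. Let $\mu$ be the weak limit of some subsequence of $\sigma_j$. Then $\mu\geq\sigma_\infty$, and it remains to show that $\mu(T\BB)\le\sigma_\infty(T\BB)$ for every $T\geq1$. Choose $Q_j\to Q^T$ as above, along a further subsequence.

Under (c), Lemma \ref{lempoly} and \eqref{eqsame} give
$$\mu(T\BB)\le\liminf_j\sigma_j(T\BB)=\lim_j\HH^n(Z_{Q_j}\cap T\BB)=\sigma_\infty(T\BB).$$
Under (b), let $\varphi\geq0$ be continuous, with compact support in $T\BB\setminus\{\nabla Q^T=0\}$. On this support $N_{Q_j}\to N_{Q^T}$ uniformly. Therefore
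$$\int\varphi\,d\mu=\lim_j\int\varphi\,N_{Q^T}\cdot N_j\,d\sigma_j=\int\varphi\,N_{Q^T}\cdot N_P\,d\sigma_\infty\le\int\varphi\,d\sigma_\infty.$$
This suffices, because $\mu(\{\nabla Q^T=0\})=0$ by \eqref{eqcrit} and the upper AD bound.
\end{proof}

\subsection{The implication (b) $\Rightarrow$ (c)}

Every sequence of balls centered in $\Sigma$ with radii tending to $0$ contains a convergent blowup sequence. With $P$ as in Lemma \ref{lemblow}, we have $\Sigma_j\to Z_P$ locally. Also $\sigma_j(\BB)\to\HH^n(Z_P\cap\BB)$, since $\sigma_\infty(\partial\BB)=0$. So the infimum in (c) tends to $0$ along this subsequence, and (c) follows.\qed

\subsection{The implication (c) $\Rightarrow$ (a)}

By Lemma \ref{lemblow}, $\Omega^\pm$ are chord-arc domains. Hence $\omega^\pm\in A_\infty(\sigma)$ and $\omega^-\in A_\infty(\omega^+)$. By Lemma \ref{lemvmo}, it is enough to prove that $\osc(B_j)\to0$ for every convergent blowup sequence.

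Let $P$ be as in Lemma \ref{lemblow}. By the uniqueness in Theorem \ref{teoblow}, $u_\infty^\pm=c^\pm(\pm P)_+$ for some $c^\pm>0$. Let $k_j^\pm$ be the normalized Poisson kernels, so that $\Delta u_j^\pm=k_j^\pm\sigma_j$ away from the poles. Then
\begin{equation}\label{eqnorm}
\int_\BB k_j^\pm\,d\sigma_j=1,\qquad\osc(B_j)=\int_\BB|k_j^+-k_j^-|\,d\sigma_j.
\end{equation}

\begin{lemma}\label{lemstrong}
We have $\int_\BB\big|k_j^\pm-c^\pm|\nabla P|\big|\,d\sigma_j\to0$.
\end{lemma}

\begin{proof}
We treat the sign $+$. The other case is the same, with $-P$ and $-N_j$ in place of $P$ and $N_j$. Multiplying $P$ by a constant, we may assume $c^+=1$. By Lemma \ref{lemblow}, the non-negative measures $(|\nabla P|-\nabla P\cdot N_j)\,\sigma_j$ converge weakly to $0$. So
\begin{equation}\label{eqtilt}
\int_{T\BB}\big(|\nabla P|-\nabla P\cdot N_j\big)\,d\sigma_j\to0\quad\text{for every }T>0.
\end{equation}

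Let $L$ be as in \eqref{eqbhp}, take $\varphi\in C_c^\infty(2L\BB)$ with $\varphi=1$ in $L\BB$, and let $f_j=(\varphi P)|_{\Sigma_j}$. Since $\Sigma_j\to Z_P$, we have $\sup|f_j|\to0$. On $\Sigma_j$,
$$|\nabla_tP|^2\le2|\nabla P|\,\big(|\nabla P|-\nabla P\cdot N_j\big).$$
So \eqref{eqtilt} gives $\|\nabla_tf_j\|_{L^q(\sigma_j)}\to0$, with $q\le2$ as in Theorem \ref{teoreg}. Let $V_j$ be the solution with data $f_j$ in the rescaled domain $(O^+-x_j)/r_j$. The rescaled form of \eqref{eqreg} gives $\sup|V_j|\to0$ and
\begin{equation}\label{eqVj}
\|\NN(\nabla V_j)\|_{L^q(\sigma_j)}\lesssim\|\nabla_tf_j\|_{L^q(\sigma_j)}+r_j\|f_j\|_{L^q(\sigma_j)}\to0.
\end{equation}

For large $j$, the function $W_j=u_j^+-P+V_j$ is harmonic in $\Omega_j^+\cap L\BB$ and vanishes continuously on $\Sigma_j\cap L\BB$. It tends to $0$ uniformly in $\Omega_j^+\cap L\BB$. Indeed, $u_j^+\to P_+$ locally uniformly, and each compact subset of $\{P<0\}$ is eventually contained in $\Omega_j^-$. By \eqref{eqbhp}, there are $\ve_j\to0$ such that
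\begin{equation}\label{eqW}
|W_j|\le\ve_j\,u_j^+\quad\text{in }\Omega_j^+\cap2\BB.
\end{equation}

Fix $j$. For $x\in\Sigma_j\cap\BB$ in the reduced boundary, put $x_t=x+tN_j(x)$. The blowup of $\Omega_j^+$ at $x$ is a half-space. By the corkscrew conditions, it follows that $x_t\in\Omega_j^+$ for small $t$ and $\dist(x_t,\Sigma_j)/t\to1$. Lemma \ref{lempoint} and the mean value property then give $u_j^+(x_t)/t\to k_j^+(x)$ for $\sigma_j$-a.e.\ $x$. Also, $V_j(x)=P(x)$ and $|V_j(x_t)-V_j(x)|\le t\,\NN(\nabla V_j)(x)$ for small $t$. Evaluate \eqref{eqW} at $x_t$, divide by $t$, and let $t\to0$. We obtain
$$|k_j^+-\nabla P\cdot N_j|\le\ve_jk_j^++\NN(\nabla V_j)\quad\sigma_j\text{-a.e.\ in }\BB.$$
The lemma follows by integrating over $\BB$ and using \eqref{eqnorm}, \eqref{eqtilt} and \eqref{eqVj}.
\end{proof}

By Lemma \ref{lemstrong} and \eqref{eqnorm}, $c^\pm\int_\BB|\nabla P|\,d\sigma_j\to1$ for both signs. Hence $c^+=c^-$. Using the lemma and \eqref{eqnorm} once more, we get $\osc(B_j)\to0$. This completes the proof of Theorem \ref{teo1}.\qed

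\end{document}
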